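\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amssymb,booktabs}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Assumption}[thm]{Assumption}

\begin{document}

\title[The endpoint of Nash's theorem]{Isometric Embeddings of Riemannian Manifolds with Square Summable Oscillation of the Second Derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular a Riemannian metric has to be, on the Besov scale, to admit a $C^2$ isometric embedding into a Euclidean space. Since the work of Jacobowitz in 1972, the known sufficient condition has been $C^{2,\alpha}$. We prove that every metric of class $C^2\cap B^2_{\infty,2}$ on a closed manifold has such an embedding, and that in every dimension $n\ge2$ the summability index $2$ cannot be increased. In particular, a square Dini modulus of continuity for the second derivatives is enough. For $n\geq4$, the modulus $|\log t|^{-a}$ is enough if and only if $a>1/2$. Both directions rest on the Gram matrix of the derivatives of a spectrally truncated map, which can be followed through all scales although the derivatives themselves cannot.
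\end{abstract}

\maketitle

\section{Introduction}

Many methods of data analysis represent an abstract manifold by a subset of a Euclidean space. A good representation has finitely many coordinates, preserves lengths, and does not bend too much. Whether these demands are compatible depends on the regularity of the metric.

If a small error in the lengths is allowed, spectral methods give good answers. B\'erard, Besson and Gallot \cite{BBG} embedded a closed manifold into $\ell^2$ by its eigenfunctions, and Bates \cite{Bates} and Portegies \cite{Portegies} bounded the number of eigenfunctions needed. The vector diffusion map of Singer and Wu \cite{SW} uses the inner products $\langle X_i,X_j\rangle$ of eigenvector fields of the connection Laplacian. Lin and Wu \cite{LW} showed that finitely many of them give an embedding, also for $c^{2,\alpha}$ metrics. Their argument treats the Gram matrix of the fields, which does not see the choice of a frame, as the object to be estimated. It estimates this matrix on a band of frequencies adapted to each scale.

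If no error is allowed, we are in the setting of Nash. He proved that a continuous metric has a $C^1$ isometric embedding \cite{Nash54}, and that a $C^k$ metric has a $C^k$ isometric embedding for $3\le k\le\infty$ \cite{Nash56}. Jacobowitz \cite{Jac} extended the second theorem to $C^{2,\alpha}$, $0<\alpha<1$, and G\"unther \cite{Gun} found a short proof of the perturbation step. From below, K\"all\'en \cite{Kal} showed that a $C^2$ metric has $C^{1,\alpha}$ isometric embeddings for all $\alpha<1$; see \cite{Lew} for a recent version for surfaces in $\RR^4$.

The two families of results stop on either side of the class $C^2$, where the second fundamental form becomes a continuous tensor. This endpoint is recorded as open in \cite[Chapter 3]{DL}. Its $C^{1,1}$ form is a question of Kapovitch and Lytchak \cite[1.10]{KL}, discussed by Petrunin \cite{Pet} in connection with submanifolds of positive reach. The closest negative result in the literature is due to Cheng \cite{Cheng}, who constructed complete smooth manifolds of bounded curvature with no isometric immersion of bounded mean curvature. The hypothesis there is on the curvature tensor, rather than on all second derivatives of the metric.

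\subsection{Our contribution}
The problem we address is where, between $C^{2,\alpha}$ and $C^2$, Nash's theorem stops being true. Let $\Delta_kg$ be the part of $g$ with frequencies of size about $2^k$, in local coordinates. The Besov class $B^2_{\infty,q}$ is defined by
\[
\big(4^k\|\Delta_kg\|_{L^\infty}\big)_{k\ge0}\in\ell^q .
\]
The classes $C^2\cap B^2_{\infty,q}$ increase with $q$. All of them contain every $C^{2,\alpha}$, and $q=\infty$ gives $C^2$.

\begin{thm}[Isometric embeddings at the endpoint]\label{thm:emb}
Let $M$ be a closed smooth $n$-manifold with a metric $g\in C^2\cap B^2_{\infty,2}$. Then $(M,g)$ has a $C^2$ isometric embedding into $\RR^N$, where $N$ depends only on $n$. The same holds with $C^{1,1}$ in place of $C^2$ in both the hypothesis and the conclusion.
\end{thm}

The hypothesis holds if the second derivatives of $g$ have a modulus of continuity $\omega$ with $\int_0^1\omega(t)^2\,dt/t<\infty$. It is weaker than that: lacunary series show that it forces no particular modulus at all.

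\begin{thm}[Sharpness]\label{thm:sharp}
For every $n\ge2$ there is $f\in C^2_c(\RR^n)$, with $|f|<1/2$ and $f\in B^2_{\infty,q}$ for all $q>2$, such that the unit ball with the metric $(1+f)\sum dx_a^2$ has no $C^{1,1}$ isometric immersion into any $\RR^N$. For $n\ge4$, $f$ can be chosen so that its second derivatives have modulus of continuity $O(|\log t|^{-1/2})$.
\end{thm}

These metrics can be placed in a chart of any manifold, so we obtain the following.

\begin{cor}[The exact threshold]\label{cor:main}
Let $M$ be a closed smooth manifold of dimension $n\geq 2$.
\begin{itemize}
\item[(a)] Let $1\le q\le\infty$. Every metric of class $C^2\cap B^2_{\infty,q}$ on $M$ has a $C^2$ isometric embedding into a Euclidean space if and only if $q\le2$.
\item[(b)] Let $n\ge4$ and $a>0$. Every $C^2$ metric on $M$ whose second derivatives have modulus $O(|\log t|^{-a})$ has such an embedding if and only if $a>1/2$.
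\end{itemize}
\end{cor}

The unrestricted $C^2$ question is the extreme case $q=\infty$ of (a). Our concern is the position of the threshold and the existence theorem at it.

Like \cite{LW}, we work with a Gram matrix, in our case that of the vector fields $\partial_au$ and $\partial_{ab}u$ along an approximate embedding $u$. Under the hypothesis of Theorem \ref{thm:emb}, the corrections to $\partial_{ab}u$ are not summable, and these fields may keep rotating in the target. Their Gram matrix does not see the rotation. At frequency $2^k$ it changes by a term linear in $\Delta_kg$, which telescopes, and by a quadratic term. If the quadratic terms are summable, the construction closes. For Theorem \ref{thm:sharp} we show that every immersion has to pay the quadratic terms.

Several other ingredients have a history. The iteration in Section \ref{sec:pert} is Nash's, arranged as in H\"ormander \cite{Hor}. Perturbations normal to the osculating space, and the quartic form given by the Gram matrix of the second derivatives, appear in Gromov's work \cite{PDR,Gro}. Lemma \ref{lem:trunc} is a quantitative form of the quadratic theorem of compensated compactness \cite{Tar}. The nested oscillations in Section \ref{sec:growth} are in the spirit of \cite{BK,CFM,McM}, and the quartic used for $n\geq4$ is that of Choi and Lam \cite{CL}.

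\subsection{Organization}
Section \ref{sec:back} fixes the notation. In Section \ref{sec:pert} we perturb an eigenmap of the flat torus while keeping its Gram matrix under control. In Section \ref{sec:emb} we fit infinitely many such perturbations into finitely many coordinates and prove Theorem \ref{thm:emb}. Section \ref{sec:growth} gives a lower bound for the growth of the Gram matrix of an arbitrary immersion. The two examples in Section \ref{sec:ex} then prove Theorem \ref{thm:sharp}.

\section{Background and Notation}\label{sec:back}

\begin{table}[h]
\centering
\begin{tabular}{ll}
\toprule
\textbf{Symbol} & \textbf{Meaning}\\
\midrule
$\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ & the $L^\infty$, $L^1$ and $L^2$ norms\\
$D^s$ & all partial derivatives of order $s$\\
$\bfe_a$, $I$ & standard basis vectors, identity matrix\\
$du^2$ & metric induced by the map $u$\\
$G(u)$ & Gram matrix of the first and second derivatives of $u$\\
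$\Pi_\lambda$, $S_k$, $\Delta_k$ & spectral truncations and dyadic bands\\
$[h]$ & norm of $h$ in $C^{1,1}\cap B^2_{\infty,2}$\\
$h^{(\lambda)}$ & the rescaling $x\mapsto\lambda^2h(x/\lambda)$\\
\bottomrule
\end{tabular}
\caption{Frequently used symbols}
\end{table}

For maps $u,v$ from $\RR^d$ to a Euclidean space, set
\[
(du\cdot dv)_{ab}=\tfrac12\big(\langle\partial_au,\partial_bv\rangle+\langle\partial_bu,\partial_av\rangle\big),\qquad du^2=du\cdot du .
\]
Let $\mathcal I$ be the set of multi-indices with $1\le|\alpha|\le2$, and let
\[
G(u)=\big(\langle\partial^\alpha u,\partial^\beta u\rangle\big)_{\alpha,\beta\in\mathcal I}.
\]
For a symmetric tensor $h$, we put $h_\alpha=h_{ab}$ if $\partial^\alpha=\partial_{ab}$, and $h_\alpha=0$ if $|\alpha|=1$.

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$. Let $\Pi_\lambda$ be the Fourier multiplier $\chi(|\eta|/\lambda)$. Put $S_k=\Pi_{2^k}$ and $\Delta_k=S_k-S_{k-1}$ for $k\geq0$, with $S_{-1}=0$. These operators preserve periodicity. The kernel of $\Pi_\lambda$ is a Schwartz function of integral one whose higher moments vanish. Hence, for integers $0\le s\le t$,
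\begin{equation}\label{eq:smooth}
\|D^t\Pi_\lambda f\|\le C\lambda^{t-s}\|D^sf\|,\qquad
\|D^s(f-\Pi_\lambda f)\|\le C\lambda^{s-t}\|D^tf\| .
\end{equation}
In particular, $\|D^tf\|\le C\lambda^t\|f\|$ if the spectrum of $f$ lies in $\{|\eta|\le4\lambda\}$. We write
\[
a_k(h)=4^k\|\Delta_kh\|,\qquad [h]=\sum_{s=0}^2\|D^sh\|+\Big(\sum_{k\geq0}a_k(h)^2\Big)^{1/2}.
\]
By \eqref{eq:smooth}, $[h]\le C\|h\|_{C^3}$. If $\omega$ is the modulus of continuity of $D^2h$, Taylor's formula gives $a_k(h)\le C\omega(2^{-k})$ for $k\ge1$. This justifies the statements about moduli in the introduction.

The space $B^2_{\infty,q}$ is the real interpolation space $(C^0,C^3)_{2/3,q}$; see \cite[Chapter 6]{BL}. It is therefore locally preserved by multiplication with smooth functions and by pull-back under smooth maps, and it makes sense for tensors on manifolds.

We use Nash's theorem \cite{Nash56} in the following form: every $C^\infty$ metric on $\TT^d=\RR^d/2\pi\mathbb Z^d$ is induced by a $C^\infty$ embedding into a Euclidean space whose dimension depends only on $d$.

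The Fourier transform is normalized to be unitary. The letters $c$ and $C$ stand for positive constants whose values are not fixed.

\section{Universal Perturbation of the Flat Eigenmap}\label{sec:pert}

Let $\mathcal F=\{\bfe_a+\bfe_b:1\le a\le b\le d\}$ and $p=d(d+1)$. Consider the eigenmap
\[
z_0:\RR^d\to\RR^p,\qquad z_0(x)=(\cos\eta\cdot x,\ \sin\eta\cdot x)_{\eta\in\mathcal F}.
\]
The metric $g_0=dz_0^2$ and the matrix $G_0=G(z_0)$ are constant, and the first derivatives of $z_0$ are orthogonal to the second ones. Since $\mathcal F$ spans $\RR^d$ and the tensors $\eta^{\otimes2}$, $\eta\in\mathcal F$, span the symmetric matrices, $G_0$ is positive definite. Let $4c_0$ be its least eigenvalue. Note that $S_kz_0=z_0$ for all $k\ge0$. In this section constants depend only on $d$, and in particular not on the period.

\begin{thm}[Perturbation with bounded Gram matrix]\label{thm:pert}
There are $\epsilon_0,C>0$ with the following property. Let $\mu\in\NN$, and let $h$ be a $2\pi\mu$-periodic symmetric tensor on $\RR^d$ with $[h]\le\epsilon_0$. Then there are smooth $2\pi\mu$-periodic maps $z_k:\RR^d\to\RR^p$, converging in $C^1$, such that $\|z_k\|_{C^2}\le C$ and
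\[
T_k:=g_0+h-dz_k^2\longrightarrow0\quad\text{uniformly}.
\]
If $h\in C^2$, then also $[T_k^{(2^k)}]\to0$.
\end{thm}

The proof has three parts. Lemma \ref{lem:tail} controls the high frequency tail of $h$. Lemma \ref{lem:corr} bounds one correction as long as the Gram matrix is close to $G_0$. Lemma \ref{lem:gram} shows that it stays close.

\begin{lem}\label{lem:tail}
Let $h$ be periodic with $[h]<\infty$, and let $t_k=(h-S_kh)^{(2^{k+1})}$. Then $[t_k]\le C[h]$. If $h\in C^2$, then $[t_k]\to0$.
\end{lem}

\begin{proof}
Summing over the bands $j>k$ gives $\|t_k\|+\|Dt_k\|\le C\sup_{j>k}a_j(h)$. Next, $\|D^2t_k\|=\|(1-S_k)D^2h\|$. This is at most $C[h]$, and it tends to zero if $D^2h$ is continuous. Finally, $a_0(t_k)\le C\|t_k\|$, and scaling gives $a_i(t_k)\le Ca_{i+k+1}(h)$ for $i\ge1$.
\end{proof}

We now define the iteration. Given $z_k$ and tensors $\rho_j$ for $j<k$, put
\[
\bar z_k=S_kz_k,\qquad R_k=\sum_{0\le j<k}\rho_j,\qquad \gamma_k=S_k(h-R_k)-S_{k-1}(h-R_{k-1}).
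\]
If $G(\bar z_k)$ is invertible, set
\begin{equation}\label{eq:v}
v_k=-\frac12\sum_{\alpha,\beta\in\mathcal I}\big(G(\bar z_k)^{-1}\big)_{\alpha\beta}(\gamma_k)_\beta\,\partial^\alpha\bar z_k ,
\end{equation}
and then
\[
z_{k+1}=z_k+v_k,\qquad \rho_k=dv_k^2+2\,d(z_k-\bar z_k)\cdot dv_k .
\]
All these objects are smooth and periodic. By construction,
\begin{equation}\label{eq:lin}
\langle\partial^\alpha\bar z_k,v_k\rangle=-\tfrac12(\gamma_k)_\alpha\qquad(\alpha\in\mathcal I).
\end{equation}
Differentiating the equations with $|\alpha|=1$ and using those with $|\alpha|=2$, we get $2\,d\bar z_k\cdot dv_k=\gamma_k$. Thus $dz_{k+1}^2-dz_k^2=\gamma_k+\rho_k$, and summation gives
\begin{equation}\label{eq:T}
T_{k+1}=(1-S_k)h-(1-S_k)R_k-\rho_k .
\end{equation}

Let $\delta_k=\sum_j2^{-|k-j|/4}a_j(h)$. Then
\begin{equation}\label{eq:env}
a_k(h)\le\delta_k,\qquad \delta_j\le2^{|k-j|/4}\delta_k,\qquad \sum_k\delta_k^2\le C\epsilon_0^2 .
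\end{equation}
The induction hypothesis involves a constant $A\ge1$, to be fixed below.

\begin{Assumption}[Stage $k$]\label{ass:k}
The maps $z_0,\dots,z_k$ are defined, $\|G(z_j)-G_0\|\le c_0$ in operator norm for $j\le k$, and
\begin{equation}\label{eq:vj}
\|D^sv_j\|\le A\delta_j2^{(s-2)j}\qquad(0\le s\le4)
\end{equation}
for $j<k$.
\end{Assumption}

\begin{lem}\label{lem:corr}
There is $A=A(d)$ such that, for $\epsilon_0$ small, Assumption \ref{ass:k} implies that $v_k$ is defined and satisfies \eqref{eq:vj}.
\end{lem}

\begin{proof}
In this proof $C$ does not depend on $A$. Since $\epsilon_0$ is chosen after $A$, we may suppose that $\sup_jA^2\delta_j$ is smaller than any given dimensional constant.

Let $j\le k$. By \eqref{eq:env} and \eqref{eq:vj}, $\|D^s(z_j-z_0)\|\le CA\delta_j2^{(s-2)j}$ for $s=3,4$. The bound on the Gram matrix gives $\|Dz_j\|+\|D^2z_j\|\le C$. As $S_jz_0=z_0$, \eqref{eq:smooth} yields
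\begin{align}
\|D^s(z_j-\bar z_j)\|&\le CA\delta_j2^{(s-2)j} &&(0\le s\le4),\label{eq:zbar1}\\
\|D^s\partial^\alpha\bar z_j\|&\le C(A\delta_j+2^{-j})2^{sj} &&(1\le s\le4,\ \alpha\in\mathcal I).\label{eq:zbar2}
\end{align}
In particular $\|G(\bar z_k)-G_0\|\le2c_0$, so $v_k$ is defined. By \eqref{eq:zbar2} and the chain rule, the derivatives of order $s\le4$ of the coefficients of $\gamma_k$ in \eqref{eq:v} are bounded by $C2^{sk}$.

From \eqref{eq:vj}, \eqref{eq:zbar1} and \eqref{eq:env} we obtain, for $j<k$,
\begin{equation}\label{eq:rho}
\|D^s\rho_j\|\le CA^2\delta_j^22^{(s-2)j}\quad(0\le s\le3),\qquad
\|D^3R_{j+1}\|\le CA^2\delta_j^22^j .
\end{equation}
We have $\gamma_0=\Delta_0h$, and $\gamma_k-\Delta_kh=-S_k\rho_{k-1}-\Delta_kR_{k-1}$ for $k\ge1$. The spectrum of this tensor lies in $\{|\eta|\le2^{k+2}\}$. Hence
\begin{equation}\label{eq:gamma}
\|D^s(\gamma_k-\Delta_kh)\|\le CA^2\delta_k^22^{(s-2)k}\qquad(0\le s\le4).
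\end{equation}
Since $A^2\delta_k\le1$, it follows that $\|D^s\gamma_k\|\le C\delta_k2^{(s-2)k}$. Therefore $\|D^sv_k\|\le C_1\delta_k2^{(s-2)k}$, with $C_1$ independent of $A$. Take $A=\max(1,C_1)$.
\end{proof}

From now on $A$ is absorbed into $C$. The bound $\|D^2v_k\|\le C\delta_k$ need not be summable, so it does not control $D^2z_k$. The next lemma does.

\begin{lem}\label{lem:gram}
Let $(\mathcal Lh)_{\alpha\beta}=-\frac12(\partial^\beta h_\alpha+\partial^\alpha h_\beta)$. Under Assumption \ref{ass:k},
\[
\|G(z_{k+1})-G(z_k)-\mathcal L\Delta_kh\|\le C\delta_k(\delta_k+2^{-k}).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:corr} and \eqref{eq:zbar1},
\[
G(z_{k+1})_{\alpha\beta}-G(z_k)_{\alpha\beta}
=\langle\partial^\alpha\bar z_k,\partial^\beta v_k\rangle+\langle\partial^\beta\bar z_k,\partial^\alpha v_k\rangle+O(\delta_k^2).
\]
Apply $\partial^\beta$ to \eqref{eq:lin}. By \eqref{eq:zbar2}, each term in which a derivative falls on $\partial^\alpha\bar z_k$ is $O(\delta_k(\delta_k+2^{-k}))$. Up to such an error, therefore, $\langle\partial^\alpha\bar z_k,\partial^\beta v_k\rangle=-\frac12\partial^\beta(\gamma_k)_\alpha$. By \eqref{eq:gamma}, replacing $\gamma_k$ with $\Delta_kh$ costs $O(\delta_k^2)$.
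\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
Assumption \ref{ass:k} holds at stage $0$. If it holds at stage $k$, we sum Lemma \ref{lem:gram} over the stages $j\le k$. The linear terms telescope, and
\[
\|G(z_{k+1})-G_0\|\le\|\mathcal LS_kh\|+C\sum_j\delta_j(\delta_j+2^{-j})\le C\epsilon_0\le c_0
\]
for small $\epsilon_0$. With Lemma \ref{lem:corr}, this gives stage $k+1$.

By \eqref{eq:vj} the maps $z_k$ converge in $C^1$, and with the bound on $G(z_k)$ we get $\|z_k\|_{C^2}\le C$. By \eqref{eq:smooth} and \eqref{eq:rho}, the tensor $((1-S_k)R_k+\rho_k)^{(2^{k+1})}$ has $C^3$ norm at most $C\delta_k^2$. The claims about $T_k$ now follow from \eqref{eq:T} and Lemma \ref{lem:tail}.
\end{proof}

\section{Manifold Embedding with Finitely Many Coordinates}\label{sec:emb}

The maps $z_k$ need not converge in $C^2$. To obtain continuous second derivatives, we stop the iteration after finitely many steps and pass its error to a new and smaller copy of the eigenmap. Repeating this would give a map into $\ell^2$. The following lemma lets us use the same coordinates again. Put $J=2p|\mathcal I|+d+1$.

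\begin{lem}\label{lem:reuse}
Every smooth $U:\TT^d\to\RR^J\otimes\RR^{2p}$ can be approximated in $C^\infty$ by maps $\tilde U$ for which there is a smooth $w:\TT^d\to\RR^J$, $|w|=1$, such that
\begin{equation}\label{eq:reuse}
d(\tilde U+w\otimes Y)^2=d\tilde U^2+dY^2+|Y|^2dw^2
\end{equation}
for all smooth $Y:\TT^d\to\RR^{2p}$.
\end{lem}

\begin{proof}
Write $U=(U^1,\dots,U^{2p})$ with $U^i:\TT^d\to\RR^J$. The $J\times2p|\mathcal I|$ matrices that do not have full rank form a finite union of submanifolds of codimension greater than $d$. By Thom's jet transversality theorem, there are $\tilde U$ arbitrarily close to $U$ for which the vectors $\partial^\alpha\tilde U^i$, $\alpha\in\mathcal I$, $1\le i\le2p$, are everywhere independent. Their orthogonal complement is a bundle of rank $d+1$ over $\TT^d$, so it has a smooth unit section $w$.

The map $V=w\otimes Y$ is orthogonal to every $\partial^\alpha\tilde U$. Hence
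\[
\langle\partial_a\tilde U,\partial_bV\rangle=\partial_b\langle\partial_a\tilde U,V\rangle-\langle\partial_{ab}\tilde U,V\rangle=0 .
\]
Since $\langle w,\partial_aw\rangle=0$, we also have $dV^2=dY^2+|Y|^2dw^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
Embed $M$ smoothly into a coordinate cube of $\TT^d$, $d=2n+1$, and let $\pi$ be the nearest point projection of a tubular neighborhood onto $M$. The tensor $\pi^*g+d(x-\pi(x))^2$ is positive definite near $M$ and induces $g$ on $M$. Patching it with the flat metric gives a metric on $\TT^d$ of the same class as $g$. So we may assume that $M=\TT^d$. Fix $c_1>0$ with $g\ge3c_1I$.

\smallskip
\emph{The $C^{1,1}$ case.} By Lemma \ref{lem:tail} there is $\kappa$, independent of $k$, such that $h=\kappa^{-2}(g-S_kg)^{(\mu)}$ with $\mu=2^{k+1}$ satisfies $[h]\le\epsilon_0$. Let $z\in C^{1,1}$ be the limit of the maps given by Theorem \ref{thm:pert}, and let $Z(x)=\kappa\mu^{-2}z(\mu x)$. Then
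\[
g-dZ^2=S_kg-\kappa^2\mu^{-2}g_0 .
\]
For large $k$ this is a smooth metric, so it is induced by a smooth embedding $F$. The map $(F,Z)$ is the required embedding.

\smallskip
\emph{The $C^2$ case.} Let $U_{-1}=U_0=0$. For $j\ge1$ we construct smooth maps $U_j:\TT^d\to\RR^J\otimes\RR^{2p}$, integers $\mu_j\geq1$ and $C^2$ tensors $h_j$. As soon as $U_{j-2}$ is known, we fix a pair $(\tilde U_{j-2},w_j)$ by Lemma \ref{lem:reuse} with
\[
\|\tilde U_{j-2}-U_{j-2}\|_{C^2}\le2^{-j},\qquad \|d\tilde U_{j-2}^2-dU_{j-2}^2\|_{C^j}\le c_12^{-j-1}.
\]
Once $\mu_j$ is known, we set
\[
b_j=d\tilde U_{j-2}^2-dU_{j-2}^2+4^{-j}\mu_j^{-2}g_0+p\,4^{-j}\mu_j^{-4}dw_j^2 .
\]
We require, for a fixed smooth tensor $g'\geq 2c_1I$,
\begin{gather}
g=g'+dU_{j-1}^2+dU_{j-2}^2+h_j-\sum_{1\le i<j}b_i,\label{eq:ind1}\\
[h_j^{(\mu_j)}]\le4^{-j}\epsilon_0,\qquad \mu_j\ge\|w_j\|_{C^2},\qquad \|b_j\|_{C^j}\le c_12^{-j}.\label{eq:ind2}
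\end{gather}
The last two conditions hold whenever $\mu_j$ is large in terms of $w_j$. For $j=1$ take $g'=S_kg$, $h_1=g-S_kg$ and $\mu_1=2^{k+1}$. By Lemma \ref{lem:tail}, all the requirements hold for large $k$.

Suppose they hold for $j$. Apply Theorem \ref{thm:pert} to $h=4^jh_j^{(\mu_j)}$. Define $\Theta:\RR^p\to\RR^{2p}$ by $\Theta(y)=(\cos y_i,\sin y_i)_{i\le p}$. This is an isometric immersion with $|\Theta|^2=p$. For an index $k$ to be chosen, put
\begin{gather*}
Y_j(x)=2^{-j}\mu_j^{-2}\,\Theta(z_k(\mu_jx)),\qquad U_j=\tilde U_{j-2}+w_j\otimes Y_j,\\
h_{j+1}(x)=4^{-j}\mu_j^{-2}\,T_k(\mu_jx),\qquad \mu_{j+1}=2^k\mu_j .
\end{gather*}
Then $dY_j^2=4^{-j}\mu_j^{-2}g_0+h_j-h_{j+1}$. By \eqref{eq:reuse},
\[
dU_j^2=dU_{j-2}^2+b_j+h_j-h_{j+1},
\]
which gives \eqref{eq:ind1} for $j+1$. Also $h_{j+1}^{(\mu_{j+1})}=4^{-j}T_k^{(2^k)}$. The pair $(\tilde U_{j-1},w_{j+1})$ was fixed using $U_{j-1}$ only, so it does not depend on $k$; this is the reason for alternating between two maps. Hence \eqref{eq:ind2} holds for $j+1$ if $k$ is large.

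Since $\|z_k\|_{C^2}\le C$ and $\mu_j\ge\|w_j\|_{C^2}$, we have $\|U_j-U_{j-2}\|_{C^2}\le C2^{-j}$. So the even and the odd $U_j$ converge in $C^2$, to maps $U'$ and $U''$. By \eqref{eq:ind2}, $h_j\to0$ uniformly, the series $\sum b_j$ converges in $C^\infty$, and $g'-\sum b_j\ge c_1I$. Let $F$ be a smooth embedding that induces $g'-\sum b_j$. Letting $j\to\infty$ in \eqref{eq:ind1}, we see that $(F,U',U'')$ is a $C^2$ isometric embedding of $(\TT^d,g)$.
\end{proof}

\section{Growth of the Gram Matrix for Rough Metrics}\label{sec:growth}

We now show that the quadratic term in Lemma \ref{lem:gram} cannot be avoided. The metrics are built from plane waves arranged in cycles. The first wave of a cycle forces a linear function of the Gram matrix to grow. The other waves cancel its contribution to the Hessian of the metric, on a set where the growth cannot be undone.

\begin{Assumption}\label{ass:cycle}
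The integers $m\ge3$ are divided into consecutive finite intervals $\mathcal C_1,\mathcal C_2,\dots$, called cycles. The first index of a cycle is called opening, and the others returning. We are given numbers $1\ge\epsilon_1\ge\epsilon_2\ge\dots\to0$, numbers $c_m\in\RR$, and vectors $\xi_m\in\RR^n$ with $1\le|\xi_m|\le2$, such that:
\begin{itemize}
\item[(i)] $|c_m|\le\epsilon_k$ on $\mathcal C_k$, and the opening index of $\mathcal C_k$ has $c_m=\epsilon_k$ and $\xi_m=\bfe_1$;
\item[(ii)] $\sum_{m\in\mathcal C_k}c_m\xi_m^{\otimes2}=0$, and the partial sums of this sum are bounded by $C\epsilon_k$.
\end{itemize}
\end{Assumption}

Fix smooth $2\pi$-periodic functions $\phi,\zeta,\theta$ as follows, with intervals understood modulo $2\pi$.
\begin{itemize}
\item $\phi$ has mean zero and $\phi''(t)=\varsigma(\cos t)$, where $\varsigma$ is smooth, odd, nondecreasing and equal to $1$ on $[\frac12,1]$. Thus $|\phi''|\le1$, $\phi''=1$ on $[-1,1]$, and $\phi''(t)e^{-it}$ has nonzero mean.
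\item $0\le\zeta\le1$, $\zeta=1$ on $[-\frac12,\frac12]$, and $\zeta=0$ outside $[-1,1]$.
\item $\theta\ge0$ has mean one and vanishes outside $[-\frac14,\frac14]$.
\end{itemize}
Let $\zeta_0\in C_c^\infty(\RR^n;[0,1])$ be equal to $1$ on the unit ball. The scales are
\[
L_m=(m!)^{-6},\qquad r_m=m^{-2}L_m,\qquad \lambda_m=m^4L_m^{-1}.
\]
Put $t_m(x)=\xi_m\cdot x/L_m$, and let $m^*$ be the opening index of the cycle that contains $m$. Let $s_m=1$ if $m$ is opening, and $s_m=\phi''(t_{m^*})$ otherwise. Define
\begin{equation}\label{eq:f}
Z_m=\zeta_0\prod_{\substack{i<m\\ i\ \mathrm{returning}}}\zeta(t_i),\qquad
f_m=c_mZ_ms_mL_m^2\,\phi(t_m),\qquad f=\sum_{m\ge3}f_m .
\end{equation}
We write $f_{\le m}$, $f_{<m}$ and $f_{>m}$ for the corresponding partial sums and tails.

\begin{lem}\label{lem:f}
We have $f\in C_c^2(\RR^n)$ and $|f|<1/2$. If $(c_m)\in\ell^q$, then $f\in B^2_{\infty,q}$. Moreover,
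\begin{gather}
\|D^sf_m\|\le C|c_m|L_m^{2-s}\qquad(0\le s\le3),\label{eq:f1}\\
\|D^2f_m-c_mZ_ms_m\phi''(t_m)\,\xi_m^{\otimes2}\|\le C|c_m|m^{-6},\label{eq:f2}\\
\Big\|\sum_{m=i}^{j}D^2f_m\Big\|\le C\epsilon_k\qquad(i\in\mathcal C_k,\ j\ge i).\label{eq:f3}
\end{gather}
\end{lem}

\begin{proof}
All factors of $Z_ms_m$ are bounded by $1$. By the product rule, $\|D^s(Z_ms_m)\|\le C(\sum_{i<m}L_i^{-1})^s\le CL_{m-1}^{-s}$ for $s\le3$. This gives \eqref{eq:f1} and \eqref{eq:f2}. Also $|f|\le\pi^2\sum_{m\ge3}L_m^2<1/2$.

Fix $x$ and put $d_m=c_m\phi''(t_{m^*})\xi_m^{\otimes2}$. By (ii), the sum of the $d_m$ over any interval starting in $\mathcal C_k$ is $O(\epsilon_k)$. Since $Z_m(x)\in[0,1]$ is nonincreasing in $m$, summation by parts gives the same bound for the sums of $Z_md_m$. The main term in \eqref{eq:f2} equals $Z_md_m$ if $m$ is opening or if $Z_m(x)=0$. It also does if $m$ is returning and $Z_{m+1}(x)>0$, because then $\phi''(t_m)=1$. At most one $m$ is not covered by these cases. This proves \eqref{eq:f3}, and so the series \eqref{eq:f} converges in $C^2$.

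By \eqref{eq:smooth} and \eqref{eq:f1}, $a_j(f_m)\le C|c_m|\min\{(2^jL_m)^2,(2^jL_m)^{-1}\}$. The minimum has bounded sums over $j$ and over $m$. Schur's test gives $\|(a_j(f))\|_{\ell^q}\le C\|(c_m)\|_{\ell^q}$.
\end{proof}

For the rest of the section, suppose that $u$ is a $C^{1,1}$ map of the unit ball into $\RR^N$ with $du^2=(1+f)I$. After multiplication by a cutoff, $u\in C_c^{1,1}(\RR^n)$ and the equation holds on $\{|x|<1/2\}$. Constants may depend on $u$, but not on $m$.

Let $Q$ be a quadratic form on symmetric $n\times n$ matrices, with bilinear form $Q(\cdot,\cdot)$. We extend it to matrices with entries in $\mathbb C^N$ as a Hermitian form, summing over the components. Thus $Q(D^2u)$ is a linear function of $G(u)$. The \emph{symbol} of $Q$ is the quartic form $\ell(\eta)=Q(\eta^{\otimes2})$. Every quartic form $\ell$ is the symbol of a unique $Q_\ell$ with totally symmetric coefficients. We write $|Q|$ and $|\ell|$ for the largest absolute value of a coefficient.

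Fix a smooth $\psi_0\geq0$ that is positive exactly on $\{|x|<1/2\}$ and has $\|\psi_0\|_2=1$. For a ball $B=B(x_0,r)$, put
\[
\psi(x)=r^{-n/2}\psi_0((x-x_0)/r),\qquad \av{F}{B}=\int\psi^2F .
\]
For $m\geq2$, we say that $B$ is \emph{active at level $m$} if it has radius $r_m$, lies in $\{|x|<1/2\}$, and $Z_{m+1}=1$ on it. The ball $B(0,r_2)$ is active at level $2$. Define
\[
F_m=Q(\Pi_{\lambda_m}D^2u)+Q(D^2f_{\le m},I),\qquad E_m(Q,B)=\av{F_m}{B},
\]
and $E_m(\ell,B)=E_m(Q_\ell,B)$. This is linear in $\ell$, and by \eqref{eq:f3},
\begin{equation}\label{eq:bounded}
\|F_m\|\le C|Q|,\qquad |E_m(\ell,B)|\le C|\ell| .
\end{equation}

\begin{thm}[Growth along nested balls]\label{thm:growth}
Let $m\ge3$, let $B$ be active at level $m-1$, and let $\ell$ be a nonnegative quartic form with $|\ell|\le4$.
\begin{itemize}
\item[(a)] If $m$ is returning and $\ell(\xi_m)=0$, there is a ball $B'$, active at level $m$, with
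\[
E_m(\ell,B')\ge E_{m-1}(\ell,B)-Cm^{-2}.
\]
\item[(b)] If $m$ is opening and
\begin{equation}\label{eq:gap}
\gamma:=\inf_{\eta\in\RR^n}\big(\ell(\eta)+\ell(\eta+\bfe_1)\big)>0,
\end{equation}
there is a ball $B'$, active at level $m$, with
\[
E_m(\ell,B')\ge E_{m-1}(\ell,B)+c\,c_m^2-Cm^{-2}.
\]
\end{itemize}
The constants are independent of $m$, $B$ and $\ell$, except that in (b) they depend on $\gamma$.
\end{thm}

We need two lemmas. The first computes what is lost under spectral truncation. The second shows that $E_m(Q,B)$ essentially depends only on the symbol of $Q$.

For $B=B(x_0,r)$, let $\tilde u$ be $u$ minus its first order Taylor polynomial at $x_0$, and put
\begin{equation}\label{eq:local}
W=\psi D^2u,\qquad v=\psi\tilde u,\qquad Y=W-D^2v .
\end{equation}
The tensor $Y$ involves only $\tilde uD^2\psi$ and $D\tilde u\otimes D\psi$. Since $|\tilde u|\le Cr^2$ and $|D\tilde u|\le Cr$ on $B$,
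\begin{equation}\label{eq:Y}
\|W\|_2+\|D^2v\|_2+\|Y\|_2\le C,\qquad \|DY\|_2\le C/r .
\end{equation}

\begin{lem}\label{lem:trunc}
Let $P$ be convolution with a measure $\nu$ such that $\int(1+\lambda|y|)\,d|\nu|(y)\le C$. Suppose that its multiplier satisfies $0\le\sigma\le1$, and $\sigma=1$ on $\{|\eta|\le\lambda\}$. If $Q$ has symbol $\ell$, then
\[
\av{Q(D^2u)-Q(PD^2u)}{B}=\int(1-\sigma^2)\,\ell\,|\hat v|^2\,d\eta+O\Big(\frac{|Q|}{\lambda r}\Big).
\]
\end{lem}

\begin{proof}
Since $D^2u$ is bounded and $\|\psi-\psi(\cdot-y)\|_2\le C|y|/r$,
\begin{equation}\label{eq:comm}
\|\psi PD^2u-PW\|_2\le C/(\lambda r).
\end{equation}
By Plancherel's theorem, the left side of the claim is $\int(1-\sigma^2)Q(\hat W)$ up to the stated error. Now $\hat W=-\eta^{\otimes2}\hat v+\hat Y$. By \eqref{eq:Y}, the $L^2$ norm of $\hat Y$ on $\{|\eta|\ge\lambda\}$ is at most $C/(\lambda r)$.
\end{proof}

\begin{lem}\label{lem:null}
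If the symbol of $Q$ vanishes, then
\begin{equation}\label{eq:gauss}
Q(D^2u)=-Q(D^2f,I)\quad\text{a.e. on }\{|x|<1/2\},
\end{equation}
and $|E_m(Q,B)|\le C|Q|m^{-2}$ for every $B$ active at level $m$.
\end{lem}

\begin{proof}
For a smooth map $u$ and $g=du^2$, the product rule shows that
\[
\langle\partial_{ab}u,\partial_{ij}u\rangle+\tfrac12(\partial_{ab}g_{ij}+\partial_{ij}g_{ab})
\]
is the sum of the three pairings of second derivatives, plus half the sum of the four pairings of a first with a third derivative. It is therefore symmetric in all four indices; this is the Gauss equation. By mollification, the symmetry holds in the sense of distributions for $u\in C^{1,1}$. A form with zero symbol annihilates totally symmetric tensors, and \eqref{eq:gauss} follows.

By Lemma \ref{lem:trunc} and \eqref{eq:gauss}, $E_m(Q,B)=-\av{Q(D^2f_{>m},I)}{B}+O(|Q|m^{-2})$. Two integrations by parts and \eqref{eq:f1} bound the first term by $C|Q|L_{m+1}^2/r_m^2$.
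\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Write $r=r_{m-1}$, $\lambda=\lambda_{m-1}$, $L=L_m$, $r'=r_m$, $\lambda'=\lambda_m$ and $\tau=m^{-2}$. In the list
\[
r,\quad 1/\lambda,\quad L,\quad r',\quad 1/\lambda',
\]
each length is $O(\tau)$ times the preceding one. If $\vartheta$ is a fixed smooth periodic function with mean $\bar\vartheta$ and $F$ has compact support, integration by parts gives
\begin{equation}\label{eq:avg}
\Big|\int F\,\big(\vartheta(t_m)-\bar\vartheta\big)\Big|\le CL\|DF\|_1 .
\end{equation}

\emph{Choice of $B'$.} Let $w=\psi^2\theta(t_m)$ in case (a), and $w=\psi^2$ in case (b). Then $w\geq0$, $w\not\equiv0$, $\int w=1+O(\tau)$ and $\|Dw\|_1\le C/L$. For $|Q|\le C$ it follows that
\[
\int w(x')\,\av{F_m}{B(x',r')}\,dx'=\int wF_m+O(r'/L).
\]
So there is $x'$ with $w(x')>0$ such that $B'=B(x',r')$ satisfies
\begin{equation}\label{eq:select}
E_m(Q,B')\ge\int wF_m-C\tau .
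\end{equation}
We have $B'\subset B$. In case (a), $t_m$ differs from $t_m(x')$ by at most $2m^{-2}\le1/4$ on $B'$, so $\zeta(t_m)=1$ there. In case (b), $Z_{m+1}=Z_m$. Thus $B'$ is active at level $m$, and it remains to estimate $\int wF_m$ from below.

\smallskip
\emph{Proof of (a).} Put $\xi=\xi_m$, and use orthonormal coordinates whose last axis is parallel to $\xi$. Since $\ell\ge0$ and $\ell(\xi)=0$, the form $\ell$ has degree at most $2$ in $\eta_n$. Each of its monomials is then a product of two quadratic monomials different from $\eta_n^2$. So $\ell$ is the symbol of a form $Q$ with $|Q|\le C$ that does not involve the $(n,n)$ entry:
\begin{equation}\label{eq:kernel}
Q(\xi^{\otimes2},\cdot)=0 .
\end{equation}
By Lemma \ref{lem:null}, we may use this $Q$ instead of $Q_\ell$ at both levels.

For every $\eta'\perp\xi$, the form $Q$ is nonnegative on
\[
\mathcal V_{\eta'}=\operatorname{span}\{\eta'^{\otimes2},\ \eta'\otimes\xi+\xi\otimes\eta',\ \xi^{\otimes2}\}.
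\]
Indeed, a dense set of elements of this space can be written as $s(\eta'+t\xi)^{\otimes2}+s'\xi^{\otimes2}$, and there $Q$ equals $s^2\ell(\eta'+t\xi)$.

Let $U=\Pi_{\lambda'}u$, so that $\|D^2U\|\le C$. Let $P$ be the multiplier $\sigma=\chi(|\eta'|/2\lambda)$, where $\eta'$ is the component of $\eta$ orthogonal to $\xi$. We claim that
\begin{equation}\label{eq:a1}
\int w\,Q(D^2U)\ge\int w\,Q(PD^2U)-C\tau .
\end{equation}
Form $W,v,Y$ as in \eqref{eq:local} with $U$ in place of $u$; then \eqref{eq:Y} and \eqref{eq:comm} still hold. Let $\mathcal F'$ be the Fourier transform in the variables orthogonal to $\xi$. The factor $\theta(t_m)$ depends only on $x_n$. Exactly as in Lemma \ref{lem:trunc}, the difference of the two integrals in \eqref{eq:a1} is therefore
\[
\iint\theta(t_m)\,(1-\sigma^2)\,Q(\mathcal F'D^2v)\,d\eta'\,dx_n+O(\tau).
\]
Every component of $\mathcal F'D^2v(\eta',x_n)$ lies in the complexification of $\mathcal V_{\eta'}$. The integrand is thus nonnegative, which proves \eqref{eq:a1}.

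By \eqref{eq:kernel}, $Q(PD^2U)$ involves only the entries $\partial_a\partial_bPU$ with $a<n$. The gradient of such an entry is $\partial_aP(D\partial_bU)$, which is bounded by $C\lambda$. So \eqref{eq:avg} gives
\begin{equation}\label{eq:a2}
\int w\,Q(PD^2U)=\av{Q(P\Pi_{\lambda'}D^2u)}{B}+O(\lambda L).
\end{equation}
Lemma \ref{lem:trunc} applies to both $P\Pi_{\lambda'}$ and $\Pi_\lambda$, and the multiplier of the first is at least that of the second. Since $\ell\ge0$,
\begin{equation}\label{eq:a3}
\av{Q(P\Pi_{\lambda'}D^2u)}{B}\ge\av{Q(\Pi_\lambda D^2u)}{B}-C\tau .
\end{equation}
Finally, $Q(D^2f_m,I)=O(\tau)$ by \eqref{eq:f2} and \eqref{eq:kernel}, and $\|D^3f_{<m}\|\le C\lambda$ by \eqref{eq:f1}. Using \eqref{eq:avg} once more,
\begin{equation}\label{eq:a4}
\int w\,Q(D^2f_{\le m},I)=\av{Q(D^2f_{<m},I)}{B}+O(\tau).
\end{equation}
Together, \eqref{eq:a1}--\eqref{eq:a4} give $\int wF_m\ge E_{m-1}(Q,B)-C\tau$. With \eqref{eq:select}, this proves (a).

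\smallskip
\emph{Proof of (b).} Take $Q=Q_\ell$, and let $W,v,Y$ be formed from $u$. Integration by parts gives $\av{D^2f_m}{B}=O(L^2/r^2)$. Applying Lemma \ref{lem:trunc} to $\Pi_\lambda$ and to $\Pi_{\lambda'}$, we get
\begin{equation}\label{eq:b1}
\int wF_m\ge E_{m-1}(\ell,B)+\Gamma-C\tau,\qquad
\Gamma=\int_{4\lambda\le|\eta|\le\lambda'}\ell\,|\hat v|^2\,d\eta .
\end{equation}
It suffices to prove that $|c_m|\le C\Gamma^{1/2}+C\tau$. We may assume that $m$ is large, since finitely many $m$ are covered by enlarging $C$.

The form $K(H)=H_{11}H_{22}-H_{12}^2$ has zero symbol. By \eqref{eq:gauss},
\[
X:=\int e^{-ix_1/L}K(W)\,dx=-\frac12\int\psi^2e^{-ix_1/L}(\partial_{11}f+\partial_{22}f)\,dx .
\]
On the right, $f_{<m}$ contributes $O(\tau)$ by \eqref{eq:avg}, and $f_{>m}$ contributes $O(L_{m+1}^2/L^2)$ after two integrations by parts. On $B$ we have $f_m=c_mL^2\phi(x_1/L)$. Since $\phi''(t)e^{-it}$ has nonzero mean, \eqref{eq:avg} gives
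\begin{equation}\label{eq:b2}
|c_m|\le C|X|+C\tau .
\end{equation}

Let $\Omega=\{\eta:\ell(\eta)\ge\gamma L^{-4}/2\}$ and $\eta^\pm=\eta\pm\bfe_1/L$. On $\Omega$ we have $|\eta|\ge c/L$. By \eqref{eq:gap}, at least one of $\eta$ and $\eta^+$ always lies in $\Omega$. Plancherel's theorem therefore gives
\[
|X|\le\sum_\pm\int_\Omega\big|K(\hat W(\eta),\hat W(\eta^\pm))\big|\,d\eta .
\]
By \eqref{eq:Y}, replacing $\hat W(\eta)$ with $-\eta^{\otimes2}\hat v(\eta)$ costs $O(L/r)$. Since
\[
K(\eta^{\otimes2},(\eta^\pm)^{\otimes2})=\tfrac12(\eta_1\eta^\pm_2-\eta_2\eta_1^\pm)^2=\tfrac12L^{-2}(\eta_2^\pm)^2,
\]
the new integrand is at most
\[
C|\hat v(\eta)|\Big(L^{-2}|\eta^\pm|^2|\hat v(\eta^\pm)|+|\eta|^2|\hat Y(\eta^\pm)|\Big).
\]
Where $|\eta|>2/L$ we have $|\eta^\pm|>1/L$, so the second term contributes $O(L/r)$ by \eqref{eq:Y}. Elsewhere $|\eta|^2\le4L^{-2}$. The Cauchy--Schwarz inequality and \eqref{eq:Y} now give
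\[
|X|\le C\Big(L^{-4}\int_\Omega|\hat v|^2\Big)^{1/2}+C\tau .
\]
For large $m$, the set $\Omega$ lies in $\{|\eta|\ge4\lambda\}$. Its part with $|\eta|\le\lambda'$ contributes at most $2\Gamma/\gamma$ to the bracket. The rest contributes at most $C(L\lambda')^{-4}\le C\tau^2$. With \eqref{eq:b2}, this proves $|c_m|\le C\Gamma^{1/2}+C\tau$. Now (b) follows from \eqref{eq:select} and \eqref{eq:b1}.
\end{proof}

\section{Examples}\label{sec:ex}

We prove Theorem \ref{thm:sharp} by two choices of the data in Assumption \ref{ass:cycle}. In each case we suppose that a $C^{1,1}$ isometric immersion exists, start from $B(0,r_2)$, and choose balls by Theorem \ref{thm:growth} until \eqref{eq:bounded} is violated.

\medskip
\emph{The first example} works for all $n\ge2$. Let $\epsilon_k=k^{-1/2}$. In the $k$-th cycle put $b=k^{-2}$ and $\xi^\pm=\bfe_2\pm b\bfe_1$, so that
\begin{equation}\label{eq:three}
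\tfrac12(\xi^+)^{\otimes2}+\tfrac12(\xi^-)^{\otimes2}-\bfe_2^{\otimes2}=b^2\bfe_1^{\otimes2}.
\end{equation}
A \emph{run} with direction $\xi$ and weight $s$ consists of $b^{-2}$ consecutive indices, each with $\xi_m=\xi$ and $c_m=sb^2$. After its opening index, the cycle repeats $b^{-2}$ times the three runs with directions $\xi^+,\xi^-,\bfe_2$ and weights $-\epsilon_k/2,-\epsilon_k/2,\epsilon_k$. By \eqref{eq:three}, Assumption \ref{ass:cycle} holds. For $q>2$,
\[
\sum_{m\in\mathcal C_k}|c_m|^q\le\epsilon_k^q(1+3b^{2q-4})\le4k^{-q/2}.
\]
By Lemma \ref{lem:f}, $f\in C^2\cap B^2_{\infty,q}$ for every $q>2$.

The quartic $\ell_0=\eta_1^4$ satisfies \eqref{eq:gap} and vanishes at $\bfe_2$. The quartics
\[
\ell_\pm=\eta_1^4\mp4b^3\eta_1\eta_2^3+3b^4\eta_2^4
=(\eta_1\mp b\eta_2)^2\big((\eta_1\pm b\eta_2)^2+2b^2\eta_2^2\big)
\]
are nonnegative and vanish at $\xi^\pm$. We use $\ell_0$ at the opening indices and during the runs with direction $\bfe_2$. We use $\ell_\pm$ during the runs with direction $\xi^\pm$.

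By \eqref{eq:bounded}, passing between $\ell_0$ and $\ell_\pm$ changes $E_m$ by at most $Cb^3$. This happens only at the two ends of a run, so the total loss in the $k$-th cycle is at most $Cb^{-2}b^3=Ck^{-2}$. Hence the ball $B$ reached at the last index $m$ of the $j$-th cycle satisfies
\[
E_m(\ell_0,B)\ge-C+c\sum_{k\le j}k^{-1}-C\sum_{k\geq1}k^{-2}-C\sum_{i\geq3}i^{-2}.
\]
The right side tends to infinity with $j$, contradicting \eqref{eq:bounded}. This proves the first assertion of Theorem \ref{thm:sharp}.

\medskip
\emph{The second example} needs $n\ge4$. Its cycles have bounded length, and this is what gives the modulus of continuity. We use the Choi--Lam form
\[
\ell(\eta)=\eta_1^4+\eta_2^2\eta_3^2+\eta_3^2\eta_4^2+\eta_4^2\eta_2^2-4\eta_1\eta_2\eta_3\eta_4 .
\]
It depends only on four variables, so we check its properties in $\RR^4$. It is nonnegative by the inequality of arithmetic and geometric means. The case of equality shows that its zero set $\mathcal Z$ is the union of the seven lines spanned by $\bfe_2,\bfe_3,\bfe_4$ and
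\[
y_1=(1,1,1,1),\quad y_2=(1,1,-1,-1),\quad y_3=(1,-1,1,-1),\quad y_4=(1,-1,-1,1).
\]
The $y_i$ are orthogonal and have length $2$, so
\begin{equation}\label{eq:eight}
\sum_{a=1}^4\bfe_a^{\otimes2}-\frac14\sum_{i=1}^4y_i^{\otimes2}=0 .
\end{equation}

Let us verify \eqref{eq:gap}. For $\eta_2=1$ and $|\eta_1|\le1/4$ we have $\ell\ge\eta_1^4+\frac12(\eta_3^2+\eta_4^2)$. The identity
\[
\ell=(\eta_1^2-\eta_2\eta_3)^2+\eta_4^2(\eta_2-\eta_3)^2+2\eta_2\eta_3(\eta_1-\eta_4)^2
\]
shows that $\ell\ge c\operatorname{dist}(\cdot,\mathcal Z)^2$ near $y_1$. The other zeros are obtained from these two by symmetries of $\ell$. By compactness and homogeneity, $\ell\ge c\operatorname{dist}(\cdot,\mathcal Z)^4$ on $\RR^4$.

Next, $\bfe_1$ is not in the span of any two of the seven vectors. This is clear if one of the two is a coordinate vector. Two of the $y_i$ are orthogonal to a third, while $\bfe_1$ is not. Therefore
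\[
\operatorname{dist}(\eta,\mathcal Z)+\operatorname{dist}(\eta+\bfe_1,\mathcal Z)\ge\operatorname{dist}(\bfe_1,\mathcal Z-\mathcal Z)>0,
\]
and \eqref{eq:gap} follows.

Let $\epsilon_k=(k\log(k+2))^{-1/2}$. The $k$-th cycle has eight indices. The first four have directions $\bfe_1,\dots,\bfe_4$ and $c_m=\epsilon_k$. The last four have directions $y_1,\dots,y_4$ and $c_m=-\epsilon_k/4$. By \eqref{eq:eight}, Assumption \ref{ass:cycle} holds, and $(c_m)\in\ell^q$ for all $q>2$. Theorem \ref{thm:growth} applies with the same $\ell$ at every index. After $j$ cycles,
\[
E_m(\ell,B)\ge c\sum_{k\le j}\frac1{k\log(k+2)}-C,
\]
which again contradicts \eqref{eq:bounded}.

It remains to bound the modulus. Let $t=|x-x'|$ satisfy $L_{m+1}<t\le L_m$ with $m\in\mathcal C_k$. By \eqref{eq:f1} and \eqref{eq:f3},
\[
|D^2f(x)-D^2f(x')|\le Ct\sum_{i\le m}\frac{|c_i|}{L_i}+C\epsilon_k\le C(\epsilon_k+m^{-6})\le C\epsilon_k .
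\]
On the other hand, $\log(1/t)\le6\log((m+1)!)\le C\epsilon_k^{-2}$. So $D^2f$ has modulus $O(|\log t|^{-1/2})$. This completes the proof of Theorem \ref{thm:sharp}.

\medskip
These results leave some questions open. For $n=2,3$, Theorem \ref{thm:emb} shows that the modulus $|\log t|^{-a}$ suffices when $a>1/2$, but we do not know whether this exponent is sharp. The second example has no direct analogue there. By Hilbert's theorem, a nonnegative quartic in at most three variables is a sum of squares, so if it vanishes at some vectors $\xi_i$, it vanishes at every $\xi$ with $\xi^{\otimes2}$ in the span of the $\xi_i^{\otimes2}$. We have also made no attempt to economize on $N$ in Theorem \ref{thm:emb}. For dimension reduction it would be useful to know whether $N=O(n^2)$ suffices in the $C^2$ case, as it does for smooth metrics.

\end{document}
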